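\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Loc}{\mathcal{L}}
\newcommand{\detp}{{\det}_{+}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Parabolic Monge--Amp\`ere equations with H\"older data]{Second derivative H\"older regularity for parabolic Monge--Amp\`ere equations and Gauss curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove parabolic counterparts of Caffarelli's interior $W^{2,r}$ and $C^{2,\alpha}$ theorems for the equation $-u_t(\det D^2u)^p=f(x,t,u,Du)$, in every dimension and for every $p>0$. When $f$ is positive and H\"older continuous, a viscosity solution is classical near a point exactly when some parabolic section at that point is compactly contained in the domain. We assume no time derivative of $f$, no bound on $u_t$, and no boundary condition. It follows that a convex body moving by a power of its Gauss curvature, with a H\"older coefficient, is $C^{2,\alpha}$ at every point which has left the initial hypersurface.
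\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Parabolic Monge--Amp\`ere equations govern the contraction of convex hypersurfaces by powers of their Gauss curvature \cite{Tso,And00}. They also arise in the maximum principle for linear parabolic equations \cite{Kry} and in a limiting case of optimal transport \cite{BK}. We write them as
\begin{equation}\label{eq:pma}
-u_t(\det D^2u)^p=f(x,t,u,Du)\quad\text{in }Q=\Omega\times(0,T),
\end{equation}
where $p>0$, $\Omega\subset\R^n$ is a convex domain, and $u$ is convex in $x$ and nonincreasing in $t$. The case $p=1$ is Krylov's equation. For a curvature flow, $u$ is the support function.

Caffarelli \cite{Caf90b} proved that a strictly convex solution of the elliptic equation is in $W^{2,r}_{loc}$ for all finite $r$ if the right-hand side is positive and continuous, and is in $C^{2,\alpha}_{loc}$ if it is positive and in $C^\alpha$. We ask whether H\"older data likewise give classical solutions of \eqref{eq:pma}. The obstacle is the time derivative. The second derivative results for rough data that we know of, due to Wang and Wang \cite{WW}, Guti\'errez and Huang \cite{GH}, and Tang \cite{Tang}, concern $p=1$ and start from two-sided bounds for $u_t$. These bounds are either assumed or obtained by differentiating the equation in time, which requires control of $f_t$ and of the boundary values. For measurable coefficients and all $p>0$, Daskalopoulos and Savin \cite{DS} proved $C^{1,\alpha}$ regularity for the Legendre transform of \eqref{eq:pma}, in particular at points where the solution separates from its initial data. Here we answer the question affirmatively, under a local geometric condition which is also necessary. To our knowledge no earlier result gives a local bound for $u_t$, or $C^{2,\alpha}$ regularity, when $f$ is only H\"older continuous in time.

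Our argument resembles the scheme Rankin \cite{Ran} used for generated Jacobian equations, which goes back to Liu \cite{Liu}, Liu, Trudinger, and Wang \cite{LTW}, and X.-J. Wang \cite{XJW}. That scheme has two parts, and our last step uses a variant of the second. First, a structural inequality restricts the shape of all small sections, so that the normalized equations stay in a bounded class. Second, the solution is compared on shrinking domains with solutions having constant right-hand side, and good shape persists because the errors are summable. In \cite{Ran} the first part comes from the A3 condition. For \eqref{eq:pma} the quantity which may degenerate is the ratio of a section's duration to its height. We control it with a shape estimate (Lemma \ref{lem:shape}) and a local Harnack inequality (Lemma \ref{lem:harnack}), both proved by comparing $u$ with transformed copies of itself.

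These two lemmas have precursors. Widening a wedge by going back in time is an idea of \cite{DS}, where the wedge lies under the Legendre transform rather than under $u$. For smooth closed hypersurfaces the Harnack inequality is due to Chow \cite{Chow} and Andrews \cite{And94}, and Bourni and Langford \cite{BL} derived it from a concavity property. Trading a multiple of the solution for a change of time scale goes back to B\'enilan and Crandall \cite{BC}. The results are stated in Section \ref{sec:main}.

\section{Viscosity solutions and parabolic sections}

Throughout, $n\geq1$, $p>0$, and
\[ q:=np+1. \]
The symbols $D$ and $\partial u$ refer to the gradient and subdifferential in $x$. For a symmetric matrix $M$ let $\detp M=\det M$ if $M\geq0$, and $\detp M=0$ otherwise. Put
\[ G(b,M)=\max\{-b,0\}(\detp M)^p,\qquad G[u]=G(u_t,D^2u). \]
The function $G$ is continuous, nonincreasing in $b$, nondecreasing in $M$, and homogeneous of degree $q$. On the cone $\{b<0,\ M>0\}$ the function $G^{1/q}$ is a geometric mean of the concave functions $-b$ and $(\det M)^{1/n}$. It is therefore concave and superadditive there.

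\begin{definition}
A continuous function $u$ satisfies $G[u]\geq f$ (respectively $G[u]\leq f$) if $G[\phi]\geq f(x,t,\phi,D\phi)$ (respectively $\leq$) at every point where a smooth $\phi$ touches $u$ locally from above (respectively below). A viscosity solution of \eqref{eq:pma} is a function $u\in C(Q)$, convex in $x$ and nonincreasing in $t$, which satisfies both inequalities.
\end{definition}

An inequality such as $\mu\leq-u_t\leq\mu'$ in a cylinder will mean the corresponding bounds for all difference quotients in time.

\begin{definition}
Let $\ell(x)$ be an affine support of $u(\cdot,t_0)$ at $x_0$. The parabolic section of height $h>0$ is
\[ Q_h=\{(x,t)\in Q;\ t\leq t_0,\ u(x,t)<\ell(x)+h\}. \]
We call $(x_0,t_0)$ localized if $Q_h\subset\subset Q$ for some such $\ell$ and $h$. The set of localized points is denoted by $\Loc$.
\end{definition}

For example, $(x_0,t_0)$ is localized if $u(\cdot,t_0)$ is strictly convex near $x_0$ and $u(x_0,t)>u(x_0,t_0)$ for some $t<t_0$. We use the following conditions on $f=f(x,t,z,y)$. The constants in F1 and F2 may depend on a compact subset of $Q\times\R\times\R^n$.

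\textbf{F0.} $f$ is positive and continuous.

\textbf{F1.} For some $\alpha_0>0$,
\[ |f(x,t,z,y)-f(x,t',z',y')|\leq C(|t-t'|+|z-z'|+|y-y'|)^{\alpha_0}. \]

\textbf{F2.} For a given $\alpha\in(0,1)$,
\[ |f(x,t,z,y)-f(x',t',z',y')|\leq C(|x-x'|+|t-t'|^{1/2}+|z-z'|+|y-y'|)^{\alpha}. \]

Clearly F2 implies F1. We write $C^{\alpha,\alpha/2}$ and $C^{2+\alpha,1+\alpha/2}$ for the parabolic H\"older spaces, and $\mathcal C_r=B_r\times(-r^2,r^2)$.

\subsection{Statement of main theorems}\label{sec:main}

\begin{theorem}\label{thm:1}
Let $u$ be a viscosity solution of \eqref{eq:pma}, with $f$ satisfying F0 and F1. Then $\Loc$ is open, $u\in C^1(\Loc)$, $u_t<0$ in $\Loc$, and $D^2u\in L^r_{loc}(\Loc)$ for every $r<\infty$.
\end{theorem}

\begin{theorem}\label{thm:2}
Let $u$ be a viscosity solution of \eqref{eq:pma}, with $f$ satisfying F0 and F2. Then $u\in C^{2+\alpha,1+\alpha/2}_{loc}(\Loc)$ and $D^2u>0$ in $\Loc$.
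\end{theorem}

\begin{remark}
A classical solution has $u_t<0$ and $D^2u>0$, so every point near which $u$ is classical is localized. Under F0 and F2, then, $\Loc$ is exactly the regular set. The exponent cannot be improved, as $u=|x|^2/2-\int_0^tf(s)\,ds$ shows.
\end{remark}

\begin{remark}
Sections can fail to be compact in two ways, and both produce singularities with $f=1$. For $n\geq3$ take $u=w(x)-t$, where $w$ is Pogorelov's singular solution of $\det D^2w=1$. For $np>1$ and a suitable $c>0$ take
\[ u=c(1-t)^{1/q}|x|^{2np/q},\qquad 0<t<1. \]
This solution is strictly convex, but it is stationary at $x=0$ and is not $C^{1,1}$ there.
\end{remark}

Our last result concerns convex bodies $K_t\subset\R^{n+1}$ whose boundaries move inward with normal speed
\begin{equation}\label{eq:gcf}
b(X,\nu,t)\,\mathcal K^p.
\end{equation}
Here $X$ is the position, $\nu$ the outer normal, and $\mathcal K$ the Gauss curvature. Viscosity solutions of this flow are defined in Section \ref{sec:gcf}. They include all limits of smooth uniformly convex solutions.

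\begin{theorem}\label{thm:3}
Let $b$ be positive, locally $C^\alpha$ in $(X,\nu)$ and locally $C^{\alpha/2}$ in $t$, where $0<\alpha<1$. Let $\{K_t\}_{0\leq t<T}$ be a viscosity solution of \eqref{eq:gcf} starting from an arbitrary convex body. If $X_0\in\partial K_{t_0}$ lies in the interior of $K_0$, then near $(X_0,t_0)$ the hypersurfaces $\partial K_t$ form a uniformly convex $C^{2+\alpha,1+\alpha/2}$ solution.
\end{theorem}

Points of $\partial K_0$ must be excluded, because flat sides and edges can persist there \cite{Ham,DS}.

\section{Background results and the shape lemma}

We need the comparison principle in a form which allows a sum of subsolutions. Its proof is in Appendix \ref{sec:app}, together with that of Lemma \ref{lem:slice}.

\begin{lemma}\label{lem:comp}
Let $D$ be a bounded relatively open subset of $\R^n\times(-\infty,t_1]$ and let $m\in\{1,2\}$. Let $v_1,\dots,v_m,w\in C(\overline D)$ satisfy $G[v_i]\geq g_i^q$ and $G[w]\leq g^q$ in the interior of $D$, where $g_i,g$ are positive, continuous, and $g<\sum g_i$. If $\sum v_i\leq w$ on $\overline D\setminus D$, then $\sum v_i\leq w$ in $D$.
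\end{lemma}

\begin{lemma}\label{lem:slice}
Suppose $u$ is convex in $x$, $\lambda\leq G[u]\leq\Lambda$, and $0<\mu\leq-u_t\leq\mu'$ in an open cylinder. Then for each $t$, in the viscosity sense,
\[ (\lambda/\mu')^{1/p}\leq\det D^2u(\cdot,t)\leq(\Lambda/\mu)^{1/p}. \]
\end{lemma}

The next lemma collects the elliptic theory we use. For (i)--(iii) see \cite{Caf90a,Caf90b,Fig}. Part (iv) is the J\"orgens--Calabi--Pogorelov theorem in its form for viscosity solutions \cite{CL}.

\begin{lemma}\label{lem:ell}
Let $w$ be convex on a convex domain, with $0<\lambda_0\leq\det D^2w\leq\Lambda_0$ in the viscosity sense.
\begin{enumerate}
\item[(i)] The set where $w$ equals a given affine support is a single point or has no extreme point in the domain.
\item[(ii)] Suppose $w\geq w(0)=0$ and $S_h=\{w<h\}$ is compactly contained in the domain. Then there is a linear map $A$ with
\[ \det A=h^{n/2},\qquad B_{1/C}\subset A^{-1}S_h\subset B_C,\qquad S_{h/2}\subset\theta_0S_h, \]
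where $C$ and $\theta_0<1$ depend only on $n,\lambda_0,\Lambda_0$.
\item[(iii)] For each $r<\infty$ there is $\eta(n,r)>0$ such that, if $\Lambda_0\leq(1+\eta)\lambda_0$ in (ii), then $\Vert D^2w\Vert_{L^r(S_{h/2})}$ is bounded in terms of $n,r,\lambda_0,h$ and $\operatorname{diam}S_h$.
\item[(iv)] If the domain is $\R^n$ and $\lambda_0=\Lambda_0$, then $w$ is a quadratic polynomial.
\end{enumerate}
\end{lemma}

We also use Y. Wang's parabolic version \cite{YW} of Savin's small perturbation theorem \cite{Sav}.

\begin{lemma}\label{lem:small}
Let $\mathcal F$ be a continuous nondecreasing function of symmetric matrices with $\mathcal F(0)=0$, which is smooth and uniformly elliptic on $\{|M|\leq\eta_0\}$. There are $\mu_0,C_0>0$, depending only on $n$, $\eta_0$, and the ellipticity and derivative bounds on this ball, with the following property. Every viscosity solution of $w_t=\mathcal F(D^2w)$ in $\mathcal C_1$ with $\sup|w|\leq\mu_0$ is smooth in $\mathcal C_{1/2}$, and
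\[ \Vert w\Vert_{C^3(\mathcal C_{1/2})}\leq C_0\sup|w|. \]
\end{lemma}

To be precise, \cite{YW} gives an interior $C^{2+\gamma,1+\gamma/2}$ bound with $|D^2w|\leq\eta_0$. The stated estimate follows by applying linear Schauder theory \cite{Lie} to $w$ and its difference quotients.

We now prove the shape lemma. It bounds from above the opening of any wedge lying under $u$ at a given height, and needs no continuity of the data.

\begin{lemma}\label{lem:shape}
Let $U$ be a bounded convex domain. Let $u\in C(\overline U\times[t_-,t_1])$ be convex in $x$ and nonincreasing in $t$, with $0<\lambda\leq G[u]\leq\Lambda$ in the interior. Assume $\min u(\cdot,t_1)=0$, and $u\geq h_0>0$ on the parabolic boundary. Put $u^*(y)=\max_{x\in\overline U}(x\cdot y-u(x,t_1))$. Then
\begin{equation}\label{eq:shape}
u^*(y)+u^*(-y)\geq c|y|^{1/\beta}\quad\text{for }|y|\leq1,
\end{equation}
where $\beta\in(0,1/2)$ depends only on $n,p,\Lambda/\lambda$, and $c>0$ depends also on $U,h_0,\sup u$.
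\end{lemma}

\begin{proof}
For $0<h\leq h_0$ let $t_h$ be the last time at which $\min_{\overline U}u(\cdot,t)=h$. It decreases as $h$ increases. Fix a unit vector $\xi$. Let $\omega(h)$ be the largest $\omega$ for which there is $d\in\R$ with
\[ u(x,t_h)\geq|\omega\,\xi\cdot x-d|\quad\text{on }\overline U. \]
Then $\omega$ is nondecreasing and bounded in terms of $U$ and $\sup u$. Choose $\delta\in(0,1/4)$ so small that
\begin{equation}\label{eq:delta}
\lambda\big(2^{-n}/(8\delta)\big)^{2p}>6^q\Lambda.
\end{equation}
We claim that
\begin{equation}\label{eq:widen}
\omega(4h/\delta)\geq(1+\delta/2)\,\omega(h)\quad\text{whenever }4h/\delta\leq h_0.
\end{equation}
Let $\psi(x)=\omega(h)\,\xi\cdot x-d$ realize $\omega(h)$, so that $u\geq|\psi|$ for $t\leq t_h$. Write $t'=t_{2h}$. We will show that
\begin{equation}\label{eq:wedge}
u(\cdot,t')\geq(1+\delta)|\psi|-h\quad\text{on }\overline U.
\end{equation}
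This implies \eqref{eq:widen}. Indeed, at the earlier time $t_{4h/\delta}$ both \eqref{eq:wedge} and $u\geq4h/\delta$ hold. Averaging them with weights $1-\delta/4$ and $\delta/4$ gives $u\geq(1+\delta/2)|\psi|$.

\textit{Step 1. [If \eqref{eq:wedge} fails there is a long flat segment]} Suppose \eqref{eq:wedge} fails at $x''$. Replacing $\psi$ by $-\psi$ if necessary, assume $\psi(x'')\geq0$. Put $w=u-\psi$, which is nonnegative for $t\leq t_h$. Then $0\leq w(x'',t')<\delta\psi(x'')-h$, so $\psi(x'')>h/\delta$.

Let $x'$ minimize $u(\cdot,t')$. Then $|\psi(x')|\leq2h$ and $w(x',t')\leq4h$. Hence
\[ \psi(x'')-\psi(x')\geq\psi(x'')/2\geq h/(2\delta). \]
So there is $s\in(0,1]$ such that $\zeta=s(x''-x')$ satisfies $D\psi\cdot\zeta=h/(2\delta)$, and $s\,\delta\psi(x'')\leq h$. By convexity, and then monotonicity in time,
\begin{equation}\label{eq:segment}
w\leq5h\quad\text{on }[x',x'+\zeta]\times[t',t_h].
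\end{equation}

\textit{Step 2. [Comparison with a stretched copy]} Let
\[ D=\{(x,t)\in U\times(t',t_h];\ u<2h\}. \]
We have $u=2h$ on $\overline D\setminus D$, while $|\psi|\leq2h$ and $w\leq4h$ on $\overline D$. Define the affine map
\[ \Phi(x)=\frac x2+\frac12\left[x'+\left(\frac12+\frac{\psi(x)}{4h}\right)\zeta\right],\qquad \det D\Phi=2^{-n}\left(1+\frac1{8\delta}\right). \]
For $(x,t)\in\overline D$ the point in square brackets lies on $[x',x'+\zeta]$. Thus $\Phi(x)\in U$. By \eqref{eq:segment} and convexity, $v(x,t):=w(\Phi(x),t)$ satisfies $0\leq v\leq5h$ on $\overline D$. Moreover $G[v]\geq\lambda(\det D\Phi)^{2p}$ and $G[6u]\leq6^q\Lambda$. So \eqref{eq:delta} and Lemma \ref{lem:comp} give
\[ v\leq5h+6(u-2h)\quad\text{in }D. \]
At a minimum point of $u(\cdot,t_h)$ the right-hand side equals $-h$. This contradiction proves \eqref{eq:wedge}.

\textit{Step 3. [Conclusion]} Iterating \eqref{eq:widen} gives $\omega(h)\leq Ch^\beta$ with $\beta=\log(1+\delta/2)/\log(4/\delta)$. Given $y=|y|\xi$, put
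\[ e=\tfrac12[u^*(y)+u^*(-y)]\geq0,\qquad d=\tfrac12[u^*(y)-u^*(-y)]. \]
Then $u(x,t_1)\geq|y\cdot x-d|-e$. If $e\geq h_0$, \eqref{eq:shape} is trivial. Otherwise take any $h\in(e,h_0]$. At time $t_h$ we may average this inequality with $u\geq h$, which gives $u\geq\frac12|y\cdot x-d|$. Hence $|y|\leq2\omega(h)\leq Ch^\beta$, and we let $h$ decrease to $e$.
\end{proof}

\section{$C^{1,\beta}$ regularity}

The shape lemma gives a H\"older continuous gradient near every localized point.

\begin{lemma}\label{lem:c1}
Let $u$ be a viscosity solution of \eqref{eq:pma} with $f$ satisfying F0, and let $(x_0,t_0)\in\Loc$. There are a bounded convex domain $U_1\ni x_0$, an open interval $I\ni t_0$, and $h_1>0$ such that:
\begin{enumerate}
\item[(i)] $\overline{U_1}\times I\subset\Loc$, and on this set $u$ is differentiable in $x$, with $u$ and $Du$ H\"older continuous in $(x,t)$.
\item[(ii)] For $(x_1,t_1)$ near $(x_0,t_0)$, the affine support $\ell_1$ of $u(\cdot,t_1)$ at $x_1$ satisfies $u-\ell_1\geq h_1$ on $\partial U_1\times I$.
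\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1. [Regularity in space]} Subtract the support $\ell$ in the definition of a localized point, and suppose $Q_{3h_0}\subset\subset Q$. Let $U=\{u(\cdot,t_0)<3h_0\}\subset\subset\Omega$. There are times $0<t_-<t_0<t_+<T$ such that $u\geq2h_0$ on the parabolic boundary of $U\times(t_-,t_+]$. On this cylinder $u$ and its subgradients are bounded, so $\lambda\leq G[u]\leq\Lambda$ for positive constants $\lambda,\Lambda$.

Let $u^*(y,t)=\max_{\overline U}(x\cdot y-u(x,t))$, which is continuous and vanishes at $(0,t_0)$. If $\rho\in(0,1)$ and $I$ are small, then for $|y|\leq\rho$ and $t_1\in I$,
\begin{equation}\label{eq:bdry}
u-x\cdot y+u^*(y,t_1)\geq h_0\quad\text{on the parabolic boundary of }U\times(t_-,t_+].
\end{equation}
So Lemma \ref{lem:shape} applies to this function, with uniform constants. Suppose $x,x'\in U$ have subgradients $y,y'\in B_\rho$ at time $t_1$. Then $x\in\partial u^*(y,t_1)$ and $x'\in\partial u^*(y',t_1)$. Applying \eqref{eq:shape} at the midpoint of $y$ and $y'$,
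\[ \tfrac12(x-x')\cdot(y-y')\geq u^*(y,t_1)+u^*(y',t_1)-2u^*\left(\tfrac{y+y'}2,t_1\right)\geq c|y-y'|^{1/\beta}. \]
Therefore
\begin{equation}\label{eq:holderx}
|y-y'|\leq C|x-x'|^\beta.
\end{equation}

Let $\Gamma=\{u(\cdot,t_0)=0\}$, a compact subset of $U$. For $x\in\Gamma$ the convex set $\partial u(x,t_0)$ contains $0$, and by \eqref{eq:holderx} it has no other point in $B_\rho$. So it equals $\{0\}$. Subdifferentials are upper semicontinuous in $(x,t)$. Hence for small $h_1$, and after shrinking $I$, all subgradients lie in $B_\rho$ on
\[ N=\{u(\cdot,t_0)\leq3h_1\}\times I. \]
By \eqref{eq:holderx}, $Du$ exists on $N$ and is $C^\beta$ in $x$. By \eqref{eq:bdry}, $N\subset\Loc$.

\textit{Step 2. [Regularity in time]} Let $(x_1,t_1)\in N$ have support $\ell_1$. Then $u\geq\ell_1$ on the parabolic boundary of $U\times(t_1,t_+]$. If $U\subset B_R$, the function
\[ \phi=\ell_1-L(t-t_1)^{1/q}(2R^2-|x|^2) \]
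satisfies $G[\phi]\geq2^{np}L^qR^2/q\geq2\Lambda$ for large $L$. Lemma \ref{lem:comp} gives $u\geq\phi$, and so
\[ 0\leq u(x_1,t_1)-u(x_1,t)\leq C(t-t_1)^{1/q}\quad\text{for }t_1\leq t\leq t_+. \]
Let $U_1=\{u(\cdot,t_0)<2h_1\}$. Comparing $Du$ with spatial difference quotients of small step $s$, we find on $\overline{U_1}\times I$ that
\[ |Du(x,t)-Du(x,t')|\leq Cs^\beta+Cs^{-1}|t-t'|^{1/q}. \]
The choice $s=|t-t'|^{1/(2q)}$ proves (i). Finally, shrink $I$ so that $u\geq3h_1/2$ on $\partial U_1\times I$. Since $\ell_1\to0$ uniformly on $U_1$ as $(x_1,t_1)\to(x_0,t_0)$, (ii) follows.
\end{proof}

On $\Loc$ we may now write the equation as
\[ G[u]=\bar f(x,t):=f(x,t,u,Du). \]
The function $\bar f$ is positive and continuous. Under F1 it is locally H\"older continuous in $t$, uniformly in $x$. In this form the equation is unchanged when an affine function of $x$ is subtracted from $u$.

\section{Interior Harnack estimate for the time derivative}

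In this section we assume F0 and F1. For $a>0$ define the backward and forward mean speeds
\[ \sigma_a^-(x,t)=\frac{u(x,t-a)-u(x,t)}a,\qquad \sigma_a^+(x,t)=\frac{u(x,t)-u(x,t+a)}a. \]
We show that the mean speed can hardly decrease from one time interval to the next. The proof compares $u$ with an average of a slower and a faster copy of itself. We have no control of $u_t$ on the lateral boundary. However $u$ lies well above its support there, so the boundary error is absorbed on multiplying $u$ by a constant close to $1$.

\begin{lemma}\label{lem:harnack}
Each point of $\Loc$ has a neighbourhood on which, for some $\kappa,a_0,C>0$,
\begin{equation}\label{eq:harnack}
\sigma_a^-\leq(1+Ca^\kappa)\,\sigma_a^+\quad\text{for all }0<a\leq a_0.
\end{equation}
\end{lemma}

\begin{proof}
Take $U_1,I,h_1$ from Lemma \ref{lem:c1}, and choose $\gamma>0$ such that on $\overline{U_1}\times I$
\begin{equation}\label{eq:gamma}
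|u(x,t)-u(x,t')|+|\log\bar f(x,t)-\log\bar f(x,t')|\leq C|t-t'|^\gamma.
\end{equation}
Given a small $a$, define $\tau$ and $r$ by $a=\tau^{1+\gamma/2}$ and $r=a/\tau$. Then
\[ r^2=\tau^\gamma,\qquad r=a^\kappa,\qquad\kappa=\gamma/(2+\gamma). \]
Let $(x_1,t_1)$ be near the given point. Translate time so that $t_1=\tau$, and subtract the support of $u(\cdot,0)$ at $x_1$. Now
\[ u(\cdot,0)\geq0,\qquad u(x_1,\tau)\leq0,\qquad u\geq h_1\text{ on }\partial U_1\times[0,\tau]. \]
By \eqref{eq:gamma} there is $C_1$ such that $w:=(1+C_1r^2)u$ satisfies $w\geq u(\cdot,0)$ on the parabolic boundary of $D=U_1\times(0,\tau]$.

For $\theta\in(0,1)$ put
\[ v_1(x,t)=(1-\theta)\,u(x,(1-r)t),\qquad v_2(x,t)=\theta\,u(x,(1+r)t). \]
Monotonicity gives $v_1+v_2\leq u(\cdot,0)$, so $v_1+v_2\leq w$ on $\overline D\setminus D$. By \eqref{eq:gamma} and the homogeneity of $G$, we have $G[v_i]\geq g_i^q$ and $G[w]\leq g^q$, where
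\begin{align*}
g_1&=(1-\theta)(1-r)^{1/q}(1-Cr^2)\,\bar f(x,0)^{1/q},\\
g_2&=\theta(1+r)^{1/q}(1-Cr^2)\,\bar f(x,0)^{1/q},\\
g&=(1+Cr^2)\,\bar f(x,0)^{1/q}.
\end{align*}
Here $C$ does not depend on $\theta$. Since
\[ (1-\theta)(1-r)^{1/q}+\theta(1+r)^{1/q}\geq1+(2\theta-1)r/q-Cr^2, \]
we obtain $g<g_1+g_2$ by taking $\theta=\frac12+C_2r$, with $C_2$ large and then $a_0$ small. Lemma \ref{lem:comp}, evaluated at $(x_1,\tau)$, gives
\[ (1-\theta)u(x_1,\tau-a)+\theta u(x_1,\tau+a)\leq w(x_1,\tau)\leq u(x_1,\tau). \]
That is, $(1-\theta)\sigma_a^-\leq\theta\sigma_a^+$ at $(x_1,\tau)$. As $\theta/(1-\theta)\leq1+Cr$, this is \eqref{eq:harnack}.
\end{proof}

The errors in \eqref{eq:harnack} are summable over dyadic scales. This yields two-sided bounds for the speed, and so shows that the duration of a small section is comparable to its height.

\begin{lemma}\label{lem:speed}
Let $(x_0,t_0)\in\Loc$. The limits $c^\pm=\lim_{a\to0}\sigma_a^\pm(x_0,t_0)$ exist and satisfy $0<c^-\leq c^+<\infty$. For every $\eta>0$ there is a neighbourhood of $(x_0,t_0)$ on which
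\begin{equation}\label{eq:speed}
c^--\eta\leq-u_t\leq c^++\eta.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1. [Summation]} We have
\[ 2\sigma_{2a}^\pm(x,t)=\sigma_a^\pm(x,t)+\sigma_a^\pm(x,t\pm a),\qquad\sigma_a^+(x,t)=\sigma_a^-(x,t+a). \]
So \eqref{eq:harnack} implies, on a smaller neighbourhood and for small $a$,
\[ \sigma_a^+\leq(1+Ca^\kappa)\sigma_{2a}^+,\qquad\sigma_{2a}^-\leq(1+Ca^\kappa)\sigma_a^-. \]
Iterating, and enlarging $C$ once, we get for all $k\geq0$
\[ \sigma^+_{2^{-k}a}\leq(1+Ca^\kappa)\sigma_a^+,\qquad\sigma^-_{2^{-k}a}\geq(1+Ca^\kappa)^{-1}\sigma_a^-. \]
For fixed $x$ the left-hand sides converge to $-u_t$ as distributions in $t$. Hence $u$ is Lipschitz in $t$, and for each $x$ and almost every $t$,
\begin{equation}\label{eq:sandwich}
(1+Ca^\kappa)^{-1}\sigma_a^-\leq-u_t\leq(1+Ca^\kappa)\sigma_a^+.
\end{equation}
For fixed $a$ the functions $\sigma^\pm_a$ are continuous. So \eqref{eq:speed} holds with
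\[ c^-=\limsup_{a\to0}\sigma_a^-(x_0,t_0),\qquad c^+=\liminf_{a\to0}\sigma_a^+(x_0,t_0). \]
In turn, \eqref{eq:speed} shows that these are limits and that $c^-\leq c^+$.

\textit{Step 2. [Positivity]} Suppose $u(x_0,t)>u(x_0,t_0)$ for all $t<t_0$. Then $\sigma_a^-(x_0,t_0)>0$, and \eqref{eq:sandwich} gives a positive lower bound for $-u_t$ near $(x_0,t_0)$. In particular $c^->0$.

In general let $t_*\leq t_0$ be the first time at which $u(x_0,t)=u(x_0,t_0)$. It is positive because $(x_0,t_0)$ is localized. The point $(x_0,t_*)$ is localized with the same support, and the previous paragraph applies to it. Thus $u(x_0,\cdot)$ decreases strictly immediately after $t_*$, which forces $t_*=t_0$.
\end{proof}

\section{$C^{2,\alpha}$ regularity}

The speed bounds give each time slice the geometry of an elliptic solution. We first normalize sections and identify the limit as a paraboloid, which proves Theorem \ref{thm:1}. Starting from a scale where $u$ is close to this paraboloid, we then compare with problems having constant right-hand side.

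\subsection{Normalization of sections}

Assume F0 and F1, and fix a point of $\Loc$. Translate it to $(0,0)$ and subtract the support, so that $u(\cdot,0)\geq u(0,0)=0$.

The set $\{u(\cdot,0)=0\}$ is compact and convex, and all its points are localized at time $0$. Near one of its extreme points, Lemmas \ref{lem:speed} and \ref{lem:slice} bound $\det D^2u(\cdot,0)$ between positive constants. By Lemma \ref{lem:ell}(i) the set is $\{0\}$. So the sections $S_h=\{u(\cdot,0)<h\}$ shrink to the origin, and Lemma \ref{lem:ell}(ii) applies to them for small $h$. Let $A_h$ be the linear map it provides. Then $\Vert A_h\Vert\to0$ as $h\to0$. Define
\[ u_h(x,t)=h^{-1}u(A_hx,ht). \]
Since $\det A_h=h^{n/2}$, this rescaling preserves both the time derivative and the Hessian determinant. In particular
\[ G[u_h]=\bar f(A_hx,ht). \]

\begin{lemma}\label{lem:blowup}
At $(0,0)$ we have $c^-=c^+=:c$. Along a sequence $h\to0$ the functions $u_h$ converge locally uniformly to $P(x)-ct$, where $P$ is a positive definite quadratic form with $c(\det D^2P)^p=f_0:=\bar f(0,0)$.
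\end{lemma}

\begin{proof}
\textit{Step 1. [Compactness]} By Lemma \ref{lem:ell}(ii), for each $k$ and all small $h$ we have $u_h(\cdot,0)\leq2^k$ on $\theta_0^{-k}B_{1/C}$. Also $u_h(\cdot,0)\geq1$ outside $B_C$. The $u_h$ are convex in $x$ and uniformly Lipschitz in $t$. So a subsequence converges locally uniformly on $\R^n\times\R$ to a solution of $G[v]=f_0$. The function $v(\cdot,0)$ is nonnegative and has bounded sublevel sets. By Lemma \ref{lem:speed},
\[ c^-\leq-v_t\leq c^+,\qquad v(0,t)=-c^-t\ \ (t\leq0),\qquad v(0,t)=-c^+t\ \ (t\geq0). \]

\textit{Step 2. [The past]} The function $\phi=v+c^-t$ is nonincreasing in $t$. For $t\leq0$ it satisfies $\phi(\cdot,t)\geq\phi(\cdot,0)\geq0$ and $\phi(0,t)=0$. By Lemma \ref{lem:slice}, Lemma \ref{lem:ell}(ii) applies to every $\phi(\cdot,t)$, $t\leq0$, with the same constants. The sections $\{\phi(\cdot,t)<1\}$ lie in a fixed ball and are normalized by maps of determinant $1$. They therefore contain a fixed ball $B$ about $0$, and $\phi(\cdot,t)\leq2^k$ on $\theta_0^{-k}B$.

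Thus, as $t\to-\infty$, $\phi(\cdot,t)$ increases to a finite convex function $P\geq0$ with $P(0)=0$. The function $P-c^-t$ is the locally uniform limit of the solutions $v(x,t-k)-c^-k$, so it is a solution too. Lemma \ref{lem:slice} gives $\det D^2P=(f_0/c^-)^{1/p}$. By Lemma \ref{lem:ell}(iv), $P$ is a positive definite quadratic form.

Let $w=v-P+c^-t$, so that $w\leq0$ and $w(0,0)=0$. If $G(b,M)\geq f_0$, the weighted arithmetic-geometric mean inequality gives
\[ \frac{-b}{c^-}+p\operatorname{tr}\big((D^2P)^{-1}M\big)\geq q\left(\frac{G(b,M)}{f_0}\right)^{1/q}\geq1+np. \]
Hence $w$ is a viscosity subsolution of the constant coefficient heat equation
\[ w_t=c^-p\operatorname{tr}\big((D^2P)^{-1}D^2w\big). \]
By the strong maximum principle, $w=0$ for $t\leq0$.

\textit{Step 3. [The future]} We now know that $v(\cdot,0)=P$, so $v\geq P-c^+$ for $0\leq t\leq1$. For $0<\epsilon<1$ the function
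\[ \underline v=(1-\epsilon)P-c^-(1-\epsilon)^{-q}t \]
satisfies $G[\underline v]=f_0/(1-\epsilon)$. It lies below $v$ on the parabolic boundary of $B_R\times(0,1]$ when $R$ is large. Lemma \ref{lem:comp} at $(0,1)$ gives $c^+\leq c^-(1-\epsilon)^{-q}$. So $c^+=c^-$, and $-v_t=c$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lem:c1}, $\Loc$ is open and $Du$ is continuous on it. By Lemmas \ref{lem:speed} and \ref{lem:blowup}, $u_t$ exists and is negative at every point of $\Loc$, and \eqref{eq:speed} shows it is continuous.

Fix $r<\infty$ and $(x_0,t_0)\in\Loc$. Since $\bar f$ and $u_t$ are continuous, Lemma \ref{lem:slice} shows that in a small cylinder about $(x_0,t_0)$ the slices satisfy the pinching condition of Lemma \ref{lem:ell}(iii). We have seen that $u(\cdot,t_0)$ touches its support only at $x_0$. So for a small fixed $h$ and all $t$ near $t_0$, the section of $u(\cdot,t)$ at $x_0$ of height $h$ is compactly contained in this cylinder, while that of height $h/2$ contains a fixed ball about $x_0$. On this ball $D^2u(\cdot,t)$ is bounded in $L^r$, uniformly in $t$.
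\end{proof}

\subsection{Perturbation of the paraboloid}

\begin{lemma}\label{lem:flat}
For each $\alpha\in(0,1)$ there is $\epsilon>0$ with the following property. Suppose $G[u]=g(x,t)$ in $\mathcal C_3$, with
\[ \tfrac12\leq-u_t\leq2,\qquad\big|u-(\tfrac12|x|^2-t)\big|\leq\epsilon,\qquad\Vert g-1\Vert_{C^{\alpha,\alpha/2}(\mathcal C_3)}\leq\epsilon. \]
Then $u\in C^{2+\alpha,1+\alpha/2}(\mathcal C_1)$ and $D^2u\geq I/2$ there.
\end{lemma}

\begin{proof}
\textit{Step 1. [Approximating problems]} Put
\[ F(M)=-\min\{(\detp M)^{-p},8\}. \]
This function is continuous and nondecreasing. For some $\eta_0>0$ it is smooth and uniformly elliptic on $\{|M-I|\leq2\eta_0\}$, and $M\geq I/2$ there. If $-b$ and $g$ lie in $[1/2,2]$, then $G(b,M)\geq g$ implies $b\leq gF(M)$, and $G(b,M)\leq g$ implies $b\geq gF(M)$. Thus $u_t=gF(D^2u)$ in the viscosity sense.

Suppose $G[v]=\tilde g$ and $1/2\leq-v_t\leq2$ near $\overline{\mathcal C_1}$. Suppose also that $\tilde g$ and a constant $g_0$ lie in $[1/2,2]$, with $|\tilde g-g_0|\leq\nu$. We claim there is a viscosity solution of
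\begin{equation}\label{eq:approx}
W_t=g_0F(D^2W)\text{ in }\mathcal C_1,\qquad|W-v|\leq16\nu.
\end{equation}
Since $|F|\leq8$, the functions $v\pm8\nu(t+1)$ are a supersolution and a subsolution of this equation. So are $v\pm C\nu(1-|x|^2)$ for large $C$. To see this, note that $-b\in[1/2,2]$ for every test function, and use
\[ \det(M+sI)^{1/n}\geq(\det M)^{1/n}+s\quad\text{for }M\geq0,\ s\geq0. \]
The minimum of the two supersolutions and the maximum of the two subsolutions both equal $v$ on the parabolic boundary. Perron's method and the comparison principle \cite[Sections 4 and 8]{CIL} give $W$ between them.

\textit{Step 2. [Induction on scales]} Fix $Z\in\mathcal C_1$ and put $g_0=g(Z)$. For constants $\theta\in(0,1/2)$ and $\epsilon_0>0$ we construct functions $P_k$, each the sum of a quadratic polynomial in $x$ and a multiple of $t$, such that $\partial_tP_k=g_0F(D^2P_k)$ and
\begin{align}
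|u-P_k|&\leq\epsilon_0\theta^{(2+\alpha)k}\quad\text{on }Z+\mathcal C_{\theta^k},\label{eq:ind1}\\
|D^2P_k-I|&\leq C\epsilon_0\sum_{j<k}\theta^{\alpha j}\leq\eta_0.\label{eq:ind2}
\end{align}
Condition \eqref{eq:ind2} says that the sections of $P_k$ keep a good shape. We start with $P_0=|x|^2/2-g_0t$, which is allowed if $3\epsilon\leq\epsilon_0$.

Given $P_k$, let
\[ v(x,t)=\theta^{-2k}u\big(Z+(\theta^kx,\theta^{2k}t)\big), \]
and let $\tilde P$ be the same rescaling of $P_k$. Step 1 applies with $\nu=C\epsilon\theta^{\alpha k}$. The function $w=W-\tilde P$ solves $w_t=\mathcal F(D^2w)$, where
\[ \mathcal F(M)=g_0\big[F(D^2P_k+M)-F(D^2P_k)\big]. \]
Also $|w|\leq2\epsilon_0\theta^{\alpha k}$ if $\epsilon$ is small compared with $\epsilon_0$. By \eqref{eq:ind2}, Lemma \ref{lem:small} applies with constants independent of $k$ and $Z$, provided $2\epsilon_0\leq\mu_0$.

Add to $\tilde P$ the Taylor polynomial of $w$ at the origin, of second order in $x$ and first order in $t$. Call the result $\tilde P'$, and scale it back to define $P_{k+1}$. Then $P_{k+1}$ solves the equation, $|D^2P_{k+1}-D^2P_k|\leq C\epsilon_0\theta^{\alpha k}$, and
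\[ |v-\tilde P'|\leq(C\epsilon+C\epsilon_0\theta^3)\,\theta^{\alpha k}\quad\text{on }\mathcal C_\theta. \]
Choose $\theta$ with $C\theta^3\leq\theta^{2+\alpha}/2$. Then choose $\epsilon_0\leq\mu_0/2$ with $C\epsilon_0/(1-\theta^\alpha)\leq\eta_0$, and finally $\epsilon$ with $C\epsilon\leq\epsilon_0\theta^{2+\alpha}/2$. This closes the induction.

\textit{Step 3. [Conclusion]} By \eqref{eq:ind1} the $P_k$ converge to a polynomial $P_Z$ with $|u-P_Z|\leq Cs^{2+\alpha}$ on $Z+\mathcal C_s$ for all $s\leq1$. The constant does not depend on $Z$. This is Campanato's characterization of $C^{2+\alpha,1+\alpha/2}(\mathcal C_1)$, and \eqref{eq:ind2} gives $D^2u\geq I/2$.
\end{proof}

\subsection{Proof of the $C^{2,\alpha}$ regularity}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Fix a point of $\Loc$ and normalize as above. By F2 and Lemma \ref{lem:c1}, $\bar f\in C^{\alpha',\alpha'/2}$ near this point for some $\alpha'\in(0,1)$. Take $P$ and $c$ from Lemma \ref{lem:blowup}, and a linear map $B$ with $P(Bx)=|x|^2/2$. The functions $\hat u_h(x,t)=u_h(Bx,t/c)$ converge to $|x|^2/2-t$ along a sequence $h\to0$, and they satisfy
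\[ G[\hat u_h]=g_h:=f_0^{-1}\bar f(A_hBx,ht/c). \]
On $\mathcal C_3$ we have $-\partial_t\hat u_h\to1$ uniformly by Theorem \ref{thm:1}, and
\[ \Vert g_h-1\Vert_{C^{\alpha',\alpha'/2}(\mathcal C_3)}\leq C(\Vert A_h\Vert+h^{1/2})^{\alpha'}\to0. \]
Lemma \ref{lem:flat} shows that $u\in C^{2+\alpha',1+\alpha'/2}$ and $D^2u>0$ near the point. Consequently $u$ and $Du$ are Lipschitz for the parabolic distance, and F2 gives $\bar f\in C^{\alpha,\alpha/2}$. We repeat the argument with $\alpha$ in place of $\alpha'$.
\end{proof}

\section{Gauss curvature flows}\label{sec:gcf}

Let $\{K_t\}_{0\leq t<T}$ be a nonincreasing family of compact convex sets with nonempty interior, continuous in the Hausdorff distance. In orthonormal coordinates $X=(y,y_{n+1})$ put
\[ u(x,t)=\max_{(y,y_{n+1})\in K_t}(x\cdot y-y_{n+1}),\qquad x\in\R^n. \]
Suppose $\partial K_t$ is smooth and uniformly convex. The point with normal $\nu(x)=(x,-1)/\sqrt{1+|x|^2}$ is then $X=(Du,x\cdot Du-u)$. At this point the inward speed is $-u_t/\sqrt{1+|x|^2}$, and $1/\mathcal K=(1+|x|^2)^{(n+2)/2}\det D^2u$. So the flow \eqref{eq:gcf} is equation \eqref{eq:pma} with
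\[ f(x,t,z,y)=(1+|x|^2)^{\frac{1-(n+2)p}2}\,b\big((y,x\cdot y-z),\nu(x),t\big). \]
We call $\{K_t\}$ a viscosity solution of \eqref{eq:gcf} if, for every choice of orthonormal coordinates, $u$ is a viscosity solution of this equation in $\R^n\times(0,T)$. This property is stable under locally uniform limits of $u$ and $b$.

\begin{proof}[Proof of Theorem \ref{thm:3}]
The function $f$ satisfies F0 and F2. Choose coordinates such that $X_0=0$ and $K_{t_0}$ contains a ball $B_\rho(se_{n+1})$ with $s>0$. Then
\[ u(x,t_0)\geq\max\big\{0,\ \rho\sqrt{1+|x|^2}-s\big\}. \]
Any outer normal at $X_0$ has negative last component. It therefore equals $\nu(x_0)$ for some $x_0$, and $u(x_0,t_0)=0$. Since $X_0$ is interior to $K_0$, there are $t_->0$ and $\rho'>0$ with $B_{\rho'}(0)\subset K_{t_-}$. Hence $u\geq\rho'$ for $t\leq t_-$. It follows that $(x_0,t_0)$ is localized, with support $\ell=0$.

By Theorem \ref{thm:2}, near $(x_0,t_0)$ we have $u\in C^{2+\alpha,1+\alpha/2}$ and $D^2u>0$, and $Du(x_0,t_0)=0$. The lower boundary of $K_t$ is the graph of the Legendre transform $u^*(\cdot,t)$. Near $(y,t)=(0,t_0)$ we have $u^*_t=-u_t$ and $D^2u^*=(D^2u)^{-1}$, evaluated at $x=(Du(\cdot,t))^{-1}(y)$. This inverse map is Lipschitz for the parabolic distance, so $u^*\in C^{2+\alpha,1+\alpha/2}$ and $D^2u^*>0$.
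\end{proof}

\appendix

\section{Viscosity arguments}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:comp}}

Suppose the conclusion fails. Replace $v_1$ by $v_1-\epsilon/(t_1-t)$, which satisfies the same differential inequality. For small $\epsilon$ the function $\sum v_i-w$ then has a positive maximum, attained only at interior points of $D$. Maximize
\[ \sum_iv_i(Z_i)-w(Z)-k\sum_i|Z_i-Z|^2 \]
over points $Z_i,Z\in\overline D$. Along a sequence $k\to\infty$ the maximizers converge to a common interior point. The theorem on sums \cite[Theorem 3.2]{CIL}, applied in all $n+1$ variables, and the continuity of $G$ give numbers $b_i$ and matrices $M_i,M$ with
\[ G(b_i,M_i)\geq g_i(Z_i)^q,\qquad G\Big(\sum b_i,M\Big)\leq g(Z)^q,\qquad\sum M_i\leq M. \]
As $g_i>0$, we have $b_i<0$ and $M_i>0$. Monotonicity and superadditivity of $G^{1/q}$ yield $\sum g_i(Z_i)\leq g(Z)$. Letting $k\to\infty$ contradicts $g<\sum g_i$.

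\subsection{Proof of Lemma \ref{lem:slice}}

Let a smooth function $\phi(x)$ touch $u(\cdot,t_1)$ strictly from above at $x_1$. Then $u-\phi-k(t-t_1)^2$ has a local maximum at points $(x_k,t_k)\to(x_1,t_1)$. The bounds on difference quotients force $b_k=2k(t_k-t_1)$ to satisfy $\mu\leq-b_k\leq\mu'$. Hence
\[ \mu'\big(\detp D^2\phi(x_k)\big)^p\geq G(b_k,D^2\phi(x_k))\geq\lambda, \]
and we let $k\to\infty$. The upper bound follows in the same way, by touching from below and using local minima of $u-\phi+k(t-t_1)^2$.

\end{document}
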